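\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\eps}{\varepsilon}

\title{Surface bundles over surfaces without multisections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct bundles of closed oriented surfaces of genus $4$ over the closed oriented surface of genus $3$ that have no section after pullback to any finite covering of the base. This answers in the negative a question of Mess, Problem 2.17 in Kirby's list. The same bundles have no flat structure whose holonomy preserves a probability measure on the fiber, and in particular no flat symplectic connection. They are assembled from holomorphic fibrations on two line arrangement complements, glued along their pseudoperiodic boundary monodromies. The obstruction is a fractional Dehn twist coefficient attached to a second holomorphic fibration of one of the two pieces.
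\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The question treated here concerns extensions of surface groups, while the example that answers it comes from lines and conics in the complex plane. We begin with the question.

Let $F\to E\to\Sigma$ be an oriented bundle whose fiber and base are closed connected oriented surfaces, with $F$ of genus $g\geq2$. A {\bf multisection} is a continuous section of the pullback of $E$ to a finite unbranched covering of $\Sigma$. One exists exactly when the sequence
\begin{equation}\label{eq:extension}
1\longrightarrow\pi_1(F)\longrightarrow\pi_1(E)\longrightarrow\pi_1(\Sigma)\longrightarrow1
\end{equation}
splits over a subgroup of finite index. Mess asked whether every such bundle has a multisection \cite[Problem 2.17]{Kir}.

The classical examples do. Hyperelliptic bundles have their Weierstrass points, and the bundles of Atiyah and Kodaira \cite{Ati,Kod} have their ramification curves. Rational homology never gives an obstruction, since the zeros of a generic vertical vector field form a surface of degree $2-2g$ over $\Sigma$. That surface is usually not a covering of $\Sigma$, and this is the whole difficulty.

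Bundles over surfaces with no \emph{section} are known: see Endo's example in \cite{Hil} and the work of Li, Litt, Salter and Srinivasan \cite{LLSS}. For Lefschetz fibrations over the sphere the section problem was settled recently by Baykur and Hamada \cite{BH}; see also \cite{Gom,HP}. The result closest to Mess's question is due to Chen and Salter \cite{CS}, who proved that for $g\geq4$ the Birman exact sequence does not split over any finite index subgroup of the mapping class group. Their base is the whole moduli space. To our knowledge, no example over a surface was known.

The flatness problem has a similar history. Morita \cite{Mor} found surface bundles with no flat connection over bases of higher dimension. Over a surface, Kotschick and Morita \cite{KM} proved that every bundle of fiber genus at least $3$ acquires a flat connection with area preserving holonomy after a fiber sum with a trivial bundle. Whether the fiber sum is needed was left open. Bestvina, Church and Souto \cite{BCS} ruled out, in certain bundles, flat connections for which a prescribed section is parallel. A survey is \cite{MT}.

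We construct bundles with fiber of genus $4$ and base of genus $3$ that have neither a multisection nor a flat structure with an invariant probability measure (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). We do not decide whether they have flat structures without an invariant measure.

The strategy has a parallel in Portilla Cuadrado's work on positive factorizations \cite{PC}. There, a pseudoperiodic homeomorphism is realized as the monodromy of a holomorphic function on a complex surface. That function is then traded for another one on the same smooth manifold, which displays a property that the Nielsen--Thurston data do not. In \cite{PC} the new function is a morsification on a Stein deformation. Here it is a second fibration. No theorem of \cite{PC} enters the proofs.

The argument goes as follows. Over $t\in\C\setminus\{0,\pm1\}$ consider the two families of five-punctured spheres
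\[
\C\setminus\{1,-1,t,-t\}\qquad\text{and}\qquad\C\setminus\{0,1,-1,t\}.
\]
In both, the monodromy around $t=0$ and around $t=\infty$ is a Dehn twist about a curve separating two punctures from three. Suppose that near each end of the base a multisection follows the rigid motion of the pieces into which the fiber decomposes. Let $p$ be the proportion of it lying on the side with two punctures, averaged over $t=0$ and $t=\infty$. In the second family, winding numbers give $p=1/3$. The total space of the first family also carries a pencil of conics. The Milnor--Wood inequality for a fractional Dehn twist coefficient attached to this pencil gives $p\geq1/2$. So multisections of this kind cannot be glued.

To obtain closed fibers we double both families along the punctures. It remains to force an arbitrary multisection to behave as supposed. We do so by inserting $N$-th powers of Dehn twists about filling curves in the gluing maps. A counting quasimorphism on a tree shows that a multisection crosses those curves only $O(1/N)$ times per sheet, whatever its degree. For large $N$ this error is too small to close the gap between $1/3$ and $1/2$.

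Several ingredients have antecedents. The first family is the complement of the deleted $B_3$ arrangement studied by Suciu \cite{Suc}. The inequality $p\geq1/2$ is related to the upper bound of Jiang and Guo on the index of a fixed point class \cite{JG}, and the Milnor--Wood inequality is applied to sections in \cite{BCS}. Leininger and Reid \cite{LR} amalgamate Veech groups along a multitwist after conjugating by high powers in its centralizer. Counting quasimorphisms go back to Brooks \cite{Bro}; see \cite{CFL} for trees. Quasimorphisms are averaged over an invariant measure by Gambaudo and Ghys \cite{GG}.

\subsection*{Outline of the paper}
Section~\ref{sec:qm} recalls quasimorphisms and introduces measured sections, which include both multisections and flat structures with an invariant measure. Section~\ref{sec:surfaces} describes the two families and computes the twist coefficients. In Section~\ref{sec:main} we glue them, bound the number of crossings (Proposition~\ref{prop:crossings}) and prove the main theorem. Section~\ref{sec:consequences} contains the consequences and some questions.

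\section{Preliminaries on quasimorphisms and measured sections}\label{sec:qm}

A function $\phi$ from a group to $\RR$ is a {\bf quasimorphism} if its {\bf defect}
\[
D(\phi):=\sup_{a,b}|\phi(ab)-\phi(a)-\phi(b)|
\]
is finite. Its {\bf homogenization} is $\bar\phi(a):=\lim_n\phi(a^n)/n$, and $\phi$ is {\bf homogeneous} if $\phi=\bar\phi$. We use the following facts \cite[Section 2.2 and Lemma 2.58]{Cal}. One has $|\bar\phi-\phi|\leq D(\phi)$ and $D(\bar\phi)\leq2D(\phi)$. Homogeneous quasimorphisms are invariant under conjugation and additive on commuting elements. It follows that
\begin{equation}\label{eq:four}
b_1b_2b_3b_4=1\quad\Longrightarrow\quad\Big|\sum_{j=1}^4\bar\phi(b_j)\Big|\leq 2D(\bar\phi)\leq4D(\phi).
\end{equation}

Let $\calT$ be a simplicial tree and let $\Omega$ be any set of oriented geodesic edge paths of length $L\geq1$. For vertices $x,y$, let $f_\Omega(x,y)$ be the number of elements of $\Omega$ contained in the oriented geodesic $[x,y]$, minus the number contained in $[y,x]$.

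\begin{lemma}\label{lem:tree}
For all vertices $x,y,z$ we have $|f_\Omega(x,y)|\leq d(x,y)$ and
\[
|f_\Omega(x,z)-f_\Omega(x,y)-f_\Omega(y,z)|\leq3L.
\]
\end{lemma}

\begin{proof}
Each subpath of length $L$ contributes $0$ or $\pm1$, which gives the first inequality. In the second, the subpaths lying in one leg of the tripod spanned by $x,y,z$ cancel in pairs. Each of the three sides has fewer than $L$ other subpaths.
\end{proof}

\begin{definition}\label{def:measured}
Let $p:G\to\Gamma$ be a surjective homomorphism of countable groups. A {\bf measured section} of $p$ consists of a probability space $\Xi$ with a measure preserving right action of $\Gamma$, and a measurable map $s:\Xi\times\Gamma\to G$, such that
\[
p(s(\xi,\gamma))=\gamma,\qquad s(\xi,\gamma\gamma')=s(\xi,\gamma)\,s(\xi\gamma,\gamma'),
\]
and such that $s(\cdot,\gamma)$ takes finitely many values for each $\gamma$. A measured section of a surface bundle is one of the projection in \eqref{eq:extension}. We write $\EE$ for expected values.
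\end{definition}

\begin{lemma}\label{lem:sources}\leavevmode
\begin{enumerate}
\item Let $G'\subset G$ be a subgroup whose image $\Gamma'$ has finite index in $\Gamma$. If $G'\to\Gamma'$ has a measured section, then so does $G\to\Gamma$.
\item A surface bundle with a multisection has a measured section.
\item Suppose that $E$ is isomorphic to $(\tilde\Sigma\times F)/\pi_1(\Sigma)$, for an action of $\pi_1(\Sigma)$ on $F$ by homeomorphisms preserving a Borel probability measure. Then $E$ has a measured section.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(\Xi,s)$ be the given measured section. Choose $r_1,\dots,r_k\in G$ whose images represent $\Gamma'\backslash\Gamma$. Given $j$ and $\gamma$, write $p(r_j)\gamma=\gamma'p(r_{j'})$ with $\gamma'\in\Gamma'$. On $\Xi\times\{1,\dots,k\}$ use the action $(\xi,j)\gamma=(\xi\gamma',j')$ and the map $((\xi,j),\gamma)\mapsto r_j^{-1}s(\xi,\gamma')r_{j'}$.

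(2) Apply (1) to the image $G'$ of a splitting over a finite index subgroup, with $\Xi$ a point.

(3) Take $\Xi=F$ and write all actions on the right. The group $\pi_1(E)$ acts on the universal covering $\tilde F$, lifting the given action, and $\pi_1(F)$ acts by deck transformations. Choose a Borel lift $\xi\mapsto\tilde\xi$ with relatively compact image. Let $s(\xi,\gamma)$ be the unique element over $\gamma$ that sends $\tilde\xi$ to $\widetilde{\xi\gamma}$. Uniqueness gives the product formula. The set of values is finite because the deck action is proper.
\end{proof}

Let $\Gamma_0\subset\Gamma$ be a subgroup and $\phi$ a quasimorphism on $p^{-1}(\Gamma_0)$. By the product formula and the invariance of the measure,
\begin{equation}\label{eq:average}
\gamma\mapsto\EE\,\phi(s(\cdot,\gamma))\ \text{ is a quasimorphism on $\Gamma_0$ of defect at most }D(\phi).
\end{equation}

\section{Preliminaries on two fibered complex surfaces}\label{sec:surfaces}

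\begin{notation}
Let $B$ be the complement in $\PP^1$ of small open round disks centered at the points $e=0,1,-1,\infty$. We parametrize the boundary circle around $e$ by $t=e+\eps$, or by $t=1/\eps$ if $e=\infty$, where $\eps$ runs counterclockwise along a small circle. Suitably based and ordered, these four loops have product $1$ in $\pi_1(B)$. Put
\begin{align*}
U_1&:=\{(t,z)\in B\times\C: z\neq1,-1,t,-t\},\\
U_2&:=\{(t,z)\in B\times\C: z\neq0,1,-1,t\}.
\end{align*}
Each $U_i$ is the complement of five disjoint sections of $B\times\PP^1$. Let $X_i$ be the real oriented blow-up along these sections. It is homotopy equivalent to $U_i$, and it is a bundle over $B$ whose fiber $P$ is a compact sphere with five holes.
\end{notation}

\subsection*{The boundary monodromies}
Over a boundary circle of $B$, some of the five points form clusters of size comparable to $|\eps|$. For $e=\infty$ this is meant in the coordinate $z/t$. Surround each cluster by a small fixed circle. We call these circles the {\bf necks}. Outside the necks the points do not move. Inside a neck they do not move in the coordinate obtained by centering at the cluster and dividing by $\eps$.

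Hence the monodromy is pseudoperiodic: it is the product of one Dehn twist about each neck, and all these twists have the same sign. For $X_1$ and $e=\pm1$ there are two necks, each surrounding two holes. In the six other cases there is one neck, which separates two holes from three.

The restriction of $X_i$ to the circle is a union of products $Q\times S^1$, one for each component $Q$ of $P$ cut along the necks. They are glued along the {\bf neck tori}. Let $\mu_Q$ be the loop $\{\mathrm{point}\}\times S^1$. The two loops $\mu_Q$ on the two sides of a neck torus differ by the neck, so they generate the fundamental group of that torus. These loops are listed in Proposition~\ref{prop:values}.

The pullback of $X_i$ to the universal covering $\tilde B$ is trivial. So every boundary line $l$ of $\tilde B$ determines an isotopy class $\sigma_l$ of systems of necks in $P$.

\begin{lemma}\label{lem:necks}
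If $l\neq l'$, no component of $\sigma_l$ is isotopic to a component of $\sigma_{l'}$.
\end{lemma}

\begin{proof}
Let $b,b'$ generate the stabilizers of $l,l'$ in the free group $\pi_1(B)$. They do not commute.

The monodromy of $X_2$ pushes the point $t$ in a four-punctured sphere, so it is injective \cite[Theorem 4.6]{FM}. It sends $b$ and $b'$ to twists about the curves $\sigma_l$ and $\sigma_{l'}$. Therefore these curves are different.

For $X_1$, the map $z\mapsto z^2$ takes the fibers to the four-pointed spheres $(\PP^1;0,1,\infty,t^2)$. The monodromy of this family is injective too, because $t\mapsto t^2$ is a covering of $\C\setminus\{0,1\}$ by $\C\setminus\{0,\pm1\}$. It sends $b$ to a nonzero power of the twist about a curve $\hat\sigma_l$, whose full preimage is $\sigma_l$. As before, $\hat\sigma_l\neq\hat\sigma_{l'}$.

In a flat metric with four cone points of angle $\pi$, these two curves are realized by closed geodesics of different slopes, which cross. The pulled back metric has no singularity on the five-punctured sphere, since the angle at $z=0$ is $2\pi$. By Gauss--Bonnet, $\sigma_l$ and $\sigma_{l'}$ bound no bigon, so their geometric intersection number is positive. On the other hand, each of them is a single orbit of curves under $z\mapsto-z$. If they had a component in common they would be isotopic, a contradiction.
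\end{proof}

\subsection*{Fractional Dehn twist coefficients}
Let $\calC$ be the space of four-point subsets of $\C^*$. A loop in $\calC$ extends to an isotopy that is the identity near $0$ and $\infty$, and so defines a mapping class of an annulus with four punctures. The mapping class group of this surface acts on $\RR$ by increasing homeomorphisms, and the central twist about the inner boundary acts as a unit translation. The translation number of this action is the fractional Dehn twist coefficient at the inner boundary \cite{Mal,IK}. It vanishes on mapping classes that fix an essential arc starting on that boundary.

We denote by $\fr:\pi_1(\calC)\to\RR$ the resulting function. We choose its sign so that a full counterclockwise rotation of a configuration about $0$ has value $1$.

\begin{lemma}\label{lem:fr}
The function $\fr$ is the homogenization of a quasimorphism of defect at most $1/2$. It vanishes on a loop of configurations that avoid a fixed ray from $0$. If along a loop one point is always strictly closer to $0$ than the other three, then $\fr$ is the winding number of that point about $0$.
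\end{lemma}

\begin{proof}
For $x,y\in\RR$ put $\kappa(x,y)=\frac12(\lfloor y-x\rfloor+\lceil y-x\rceil)$. This is invariant under increasing homeomorphisms that commute with the unit translation. It satisfies
\[
|\kappa(x,z)-\kappa(x,y)-\kappa(y,z)|\leq\tfrac12,
\]
as one checks after reducing $y-x$ and $z-y$ to $[0,1)$. So $a\mapsto\kappa(0,a(0))$ has defect at most $1/2$, and its homogenization is the translation number.

A ray that is never met gives a fixed essential arc. For the last claim, multiply the loop by a power of the full rotation, which is central, to make the winding number zero. After multiplying by a contractible loop of scalars, the closest point is stationary. The segment from $0$ to it is then a fixed essential arc.
\end{proof}

For $(t,z)\in U_1$, the four roots $u$ of
\begin{equation}\label{eq:quartic}
(u^2+2zu+t^2)(u^2+2zu+1)
\end{equation}
are distinct and nonzero, because $z^2\neq t^2$, $z^2\neq1$, $t^2\neq1$ and $t\neq0$. This defines a map $U_1\to\calC$. Up to affine maps of $\C$, the configuration depends only on $(z^2-t^2)/(z^2-1)$. The level curves of this function form the pencil of conics mentioned in the introduction.

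\begin{definition}\label{def:phi}
Let $\varphi_1:\pi_1(X_1)\to\RR$ be the pullback of $\fr$ under this map. Let $\varphi_2:\pi_1(X_2)\to\RR$ be one third of the winding number of the nowhere vanishing function $z(z-t)^2/(z^2-1)^2$ on $U_2$.
\end{definition}

Thus $\varphi_1$ is a homogeneous quasimorphism of defect at most $1$, and $\varphi_2$ is a homomorphism.

\begin{prop}\label{prop:values}
The loops $\mu_Q$ and the values of $\varphi_i$ on them are the following.
\[
\begin{array}{c|c|c|c}
\multicolumn{4}{c}{X_1}\\
e&\text{holes of }Q&\mu_Q&\varphi_1\\ \hline
0&\pm t&z=2t&1\\
0&\pm1,\infty&z=2&2\\ \hline
\infty&\pm1&z=2&0\\
\infty&\pm t,\infty&z=2t&1\\ \hline
\pm1&e,t&z=e+2\eps&0\\
\pm1&-e,-t&z=-e-2\eps&0\\
\pm1&\infty&z=0&0
\end{array}
\qquad
\begin{array}{c|c|c|c}
\multicolumn{4}{c}{X_2}\\
e&\text{holes of }Q&\mu_Q&\varphi_2\\ \hline
0&0,t&z=2t&1\\
0&\pm1,\infty&z=2&0\\ \hline
\infty&t,\infty&z=2t&1/3\\
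\infty&0,\pm1&z=2&-2/3\\ \hline
\pm1&e,t&z=e+2\eps&0\\
\pm1&0,-e,\infty&z=2&0\\
\multicolumn{4}{c}{}
\end{array}
\]
\end{prop}

\begin{proof}
Each listed loop is constant in the coordinate that trivializes $Q\times S^1$, so it is $\mu_Q$.

For $\varphi_1$ we apply Lemma~\ref{lem:fr}. In the first four rows, \eqref{eq:quartic} has a unique root of least modulus. To leading order in $\eps$ it is, respectively,
\[
(\sqrt3-2)\eps,\qquad-\eps^2/4,\qquad\sqrt3-2,\qquad-\eps/4.
\]
The winding numbers are $1,2,0,1$. In the last three rows all roots stay close to $\{\pm1,\pm\sqrt{-1}\}$, so they avoid a ray.

Along the six loops of $X_2$, the function $z(z-t)^2/(z^2-1)^2$ has order $3,0,1,-2,0,0$ in $\eps$.
\end{proof}

\begin{remark}
Suppose that the boundary loops of a multisection of $X_i$ lie in the neck tori. Write them in terms of the $\mu_Q$, and let $p_0,p_\infty$ be the total coefficients of the side with two holes at $e=0,\infty$, divided by the degree. For $X_1$, the table and \eqref{eq:four} give $3-p_0-p_\infty\leq2$, with equality for $z^2=t$. For $X_2$ they give $p_0+p_\infty=2/3$. These are the two incompatible conditions of the introduction.
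\end{remark}

\section{Main theorem}\label{sec:main}

\subsection*{Construction of the bundles}
Let $W_i\to B$ be the fiberwise double of $X_i$. Its fiber $F$ is the double of $P$, a closed surface of genus $4$. We call {\bf seams} the five curves $\partial P\subset F$, and also the hypersurfaces that they sweep out. Pull back $\varphi_i$ by the folding map $W_i\to X_i$, and write $\varphi$ for either of the two resulting functions.

Let $\beta$ be one of the eight oriented boundary circles of the bases of $W_1$ and $W_2$. Let $M_\beta$ be the $3$-manifold over it. It is a union of {\bf pieces} $Y\times S^1$ glued along neck tori, where $Y$ is the double of a component $Q$ along $Q\cap\partial P$. If $Q$ contains one, two or three holes of $P$, then $Y$ is a four-holed sphere, a two-holed torus or a two-holed surface of genus $2$, respectively. Each $Y$ contains a seam as an essential nonperipheral curve.

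We pair the eight circles, and write $\beta'$ for the partner of $\beta$. The circle $e=0$ of $W_1$ is paired with the circle $e=0$ of $W_2$, and likewise for $e=\infty$. In each $W_i$, the circle $e=1$ is paired with the circle $e=-1$.

Paired circles have neck systems of the same topological type. So some orientation reversing diffeomorphism of $P$ conjugates the monodromy over $\beta$ to the inverse of the monodromy over $\beta'$. Double it and compose with the exchange of the two halves of $F$. This gives a bundle isomorphism
\[
\theta_\beta:M_\beta\to M_{\beta'},\qquad\theta_{\beta'}=\theta_\beta^{-1},
\]
which preserves the orientation of the fiber and reverses that of the base circle. It sends seams to seams. On each piece it is a product map, and it sends $\mu_Q$ to $\mu_{Q'}^{-1}$, where $Q'$ has as many holes as $Q$.

Choose base points $o_\beta$ on neck tori with $\theta_\beta(o_\beta)=o_{\beta'}$. Put $H_\beta=\pi_1(M_\beta,o_\beta)$, and let $\deg:H_\beta\to\mathbb Z$ be the degree over $\beta$. Set
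\[
a_\beta=2\ \text{ if }e=0,\qquad a_\beta=\tfrac13\ \text{ if }e=\infty,\qquad a_\beta=0\ \text{ if }e=\pm1,
\]
and define a homogeneous quasimorphism on $H_\beta$ by
\begin{equation}\label{eq:eta}
\eta_\beta(w):=\varphi(w)-\varphi(\theta_\beta w)-a_\beta\deg w.
\end{equation}
By Proposition~\ref{prop:values} it vanishes on every $\mu_Q$, since
\[
1+1=2+0=2,\qquad 0+\tfrac13=1-\tfrac23=\tfrac13.
\]
Hence it vanishes on the fundamental group of every neck torus.

Next we choose the curves about which we twist. Fix one circle $\beta$ in each pair, and a piece $Y\times S^1$ of $M_\beta$. The surface $Y$ contains an essential nonperipheral simple closed curve $c_0$ that separates $F$. Indeed, if $Y$ has positive genus we take the boundary of a one-holed torus. Otherwise we take a curve that separates one neck and its mirror image from the other two necks.

Let $\psi$ be a pseudo-Anosov mapping class of $Y$ fixing the boundary, and put $c=\psi^r(c_0)$ and $c'=\psi^{-r}(c_0)$. Both curves separate $F$. Orbits of $\psi$ in the curve graph go to infinity \cite{MM}. So we can fix $r$ so large that
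\begin{equation}\label{eq:fill}
\text{$c\cup c'$ fills $Y$, and so do $c\cup\tau$ and $c'\cup\tau$ for every seam $\tau\subset Y$.}
\end{equation}
We take $c$, $c'$, the seams and $\partial Y$ to be geodesic for a hyperbolic metric on $Y$.

Let $V_\beta\subset M_\beta$ be the union over all pieces of the tori $c\times S^1$. Let $V_{\beta'}\subset M_{\beta'}$ be the image under $\theta_\beta$ of the union of the tori $c'\times S^1$. From now on $\beta$ is again any of the eight circles. Let $\delta_\beta$ be the automorphism of $M_\beta$ given in every fiber by a Dehn twist about each curve of $V_\beta$.

\begin{definition}\label{def:EN}
For $N\geq1$, let $E_N$ be obtained from $W_1\sqcup W_2$ by gluing $M_\beta$ to $M_{\beta'}$ with the map $\delta_{\beta'}^N\circ\theta_\beta\circ\delta_\beta^{-N}$, for each of the four pairs.
\end{definition}

This is a smooth oriented bundle with fiber $F$. Its base $\Sigma$ is closed, connected and oriented, with Euler characteristic $-4$, so it has genus $3$.

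\subsection*{Loops in the boundary}
A {\bf wall} is a component of the preimage of some $V_\beta$ in the universal covering $\tilde W_i$. It lies in a boundary component of $\tilde W_i$, which is a copy of $\tilde M_\beta$, and it separates that component.

For $w\in H_\beta$, let $\ell_\beta(w)$ be the number of walls of $\tilde M_\beta$ separating the ends of a lift of $w$. Put
\[
m_\beta(w):=\ell_\beta(w)+\ell_{\beta'}(\theta_\beta w).
\]
Both are {\bf length functions}: they are nonnegative, subadditive and invariant under inversion. Also $\ell_\beta\circ\delta_\beta=\ell_\beta$.

\begin{lemma}\label{lem:normal}
There is a constant $C$ such that the following hold for all $\beta$, all $w\in H_\beta$ and all $N$.
\begin{enumerate}
\item Some based loop representing $w$ crosses $V_\beta$ exactly $\ell_\beta(w)$ times, at points off the seams, and crosses the seams at most $C\,m_\beta(w)$ times.
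\item $|\eta_\beta(w)|\leq C\,m_\beta(w)$.
\item $|\varphi(\delta_\beta^Nw)-\varphi(w)|\leq\ell_\beta(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=V_\beta$, $V'=\theta_\beta^{-1}(V_{\beta'})$ and $m=m_\beta(w)$. The manifold $\tilde M_\beta$ is a tree of products $\tilde Y\times\RR$. Join the ends of a lift of $w$ by a path that visits each product at most once and projects in it to a geodesic of $\tilde Y$. This path crosses each component of the preimage of $V$, and of $V'$, at most once. After a small perturbation it misses the preimage of $V\cap V'$. It then projects to a loop with exactly $\ell_\beta(w)$ crossings of $V$ and $m$ crossings of $V\cup V'$.

By \eqref{eq:fill}, each component of $M_\beta\setminus(V\cup V')$ is either a disk times $S^1$ or a collar of a neck torus. It deformation retracts onto a {\bf core}, which is a circle $\{\mathrm{point}\}\times S^1$ or the neck torus. We take the cores disjoint from the seams. We choose a base point on each core, one of them being $o_\beta$.

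The set $(V\cup V')\setminus(V\cap V')$ consists of finitely many annuli. For each annulus fix a path that joins the base points of the two adjacent cores and meets $V\cup V'$ once, at a point of that annulus off the seams. Take these paths transverse to the seams. Sliding the crossings along the annuli, we deform our loop into a concatenation of $m$ of these paths or their inverses with $m+1$ loops in cores. This proves (1).

It also writes $w$ as a product of $m$ elements of a fixed finite set and $m+1$ elements conjugate into cores. Since $\eta_\beta$ vanishes on the latter, (2) follows.

To represent $\delta_\beta^Nw$, insert at each crossing of $V$ a {\bf detour} that runs $N$ times along the curve $c\times\{\mathrm{point}\}$ through that crossing. The direction of the detour is determined by the direction of the crossing. Hence
\[
\delta_\beta^Nw=h_1^{\pm N}\cdots h_k^{\pm N}\,w,\qquad k=\ell_\beta(w),
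\]
where each $h_j$ is conjugate to one of the curves $c$, with a fixed orientation. Each torus $c\times S^1$ separates $M_\beta$, so for each $c$ the two signs occur equally often. As $\varphi$ is homogeneous with defect at most $1$, we get (3).
\end{proof}

Identify $\tilde W_i$ with $\tilde B\times\tilde F$, compatibly with the seams. Let $\calT$ be the tree dual to the lifted seams. The group $\pi_1(W_i)$ acts on it. The seams are essential and pairwise nonisotopic in $F$, so no nontrivial element of $\pi_1(F)$ fixes two distinct edges.

The stabilizer in $\pi_1(F)$ of a wall $A$ is generated by an element $h_A$, which represents a simple closed curve. This element translates a line $\calT_A\subset\calT$ by the number of points in which the corresponding curve of $V_\beta$ meets the seams. A lifted detour in $A$ traces a geodesic of length at least $N$ in $\calT_A$.

\begin{lemma}\label{lem:overlap}
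There is an integer $L$, independent of $N$, such that for distinct walls $A,A'\subset\tilde W_i$ the lines $\calT_A$ and $\calT_{A'}$ have no common segment of length $L$.
\end{lemma}

\begin{proof}
The translation lengths of the elements $h_A$ take finitely many values. Let $k$ be the largest, and put $L=2k+2$. Suppose that the two lines share a segment of length $L$, and choose $h_A,h_{A'}$ translating it in the same direction. Then $h_Ah_{A'}$ and $h_{A'}h_A$ agree on its first two edges, so they are equal. Both elements are primitive in $\pi_1(F)$, and therefore $h_A=h_{A'}$.

Let $l,l'$ be the boundary lines of $\tilde B$ below $A,A'$. We have shown that the two walls determine the same curve in $F$. By \eqref{eq:fill}, the surface $Y$ that contains this curve is the subsurface filled by the curve and the seams that it meets. So $A$ and $A'$ determine the same subsurface of $F$. Its boundary contains a common component of $\sigma_l$ and $\sigma_{l'}$. Lemma~\ref{lem:necks} gives $l=l'$. Over a single boundary line, the walls correspond to the lifts of disjoint, pairwise nonisotopic curves, and such lifts are determined by their stabilizers. Hence $A=A'$.
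\end{proof}

\subsection*{The number of crossings}
Write $p:G\to\Gamma$ for $\pi_1(E_N)\to\pi_1(\Sigma)$, and suppose that $(\Xi,s)$ is a measured section. Let $\Gamma_i\subset\Gamma$ be the fundamental group of the base of $W_i$, so that $p^{-1}(\Gamma_i)=\pi_1(W_i)$. After choosing connecting paths, we regard its four boundary circles $\beta$ as elements of $\Gamma_i$ with product $1$, and $H_\beta$ as $p^{-1}\langle\beta\rangle$.

For a quasimorphism or a length function $q$ on $H_\beta$, define
\[
w_{\beta,n}(\xi):=\delta_\beta^{-N}\big(s(\xi,\beta^n)\big),\qquad
\langle q\rangle_\beta:=\lim_{n\to\infty}\frac1n\,\EE\,q(w_{\beta,n}).
\]
The limit exists by subadditivity, and for a length function it is an infimum. Note that $\langle\deg\rangle_\beta=1$.

\begin{lemma}\label{lem:partner}
We have $\langle\varphi\rangle_{\beta'}=-\langle\varphi\circ\theta_\beta\rangle_\beta$ and $\langle m_\beta\rangle_\beta=\langle\ell_\beta\rangle_\beta+\langle\ell_{\beta'}\rangle_{\beta'}$.
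\end{lemma}

\begin{proof}
In $G$, the gluing isomorphism $H_\beta\to H_{\beta'}$ is a conjugation $w\mapsto h^{-1}wh$. With $\gamma=p(h)$ we have $\beta'=\gamma^{-1}\beta^{-1}\gamma$. Put $\xi'=\xi\gamma^{-1}\beta^{-n}$. The product formula gives
\[
s(\xi,\beta'^{\,n})=s(\xi,\gamma^{-1})\,s(\xi',\beta^n)^{-1}\,s(\xi',\gamma).
\]
Thus $w_{\beta',n}(\xi)$ equals $\theta_\beta(w_{\beta,n}(\xi'))^{-1}$, up to multiplication on both sides by elements of a finite set independent of $n$. Since $\xi\mapsto\xi'$ preserves the measure, both claims follow.
\end{proof}

\begin{prop}\label{prop:crossings}
Let $N\geq L$, and let $\Lambda=\sum_\beta\langle\ell_\beta\rangle_\beta$, summed over the eight circles. Then
\[
(N-7L-2C)\,\Lambda\leq24L.
\]
\end{prop}

\begin{proof}
Fix $i\in\{1,2\}$ and an integer $R\geq1$. Until the last paragraph, $\beta$ ranges over the four circles of $W_i$. For every element $\delta_\beta^Nw$ of $H_\beta$ fix a representing loop, obtained by inserting detours in a loop as in Lemma~\ref{lem:normal}(1).

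\emph{Step 1: paths over the boundary lines.} The boundary lines of $\tilde B$ correspond to the cosets $\gamma\langle\beta\rangle\subset\Gamma_i$. A {\bf marking} $\zeta$ selects, in each of these cosets, one of the $R$ left cosets of $\langle\beta^R\rangle$ that it contains. Make these selections uniformly, independently of each other and of $\xi$. Their law is invariant under left translation. Expected values now refer to the pair $(\xi,\zeta)$.

For $\gamma$ in a selected coset of $\langle\beta^R\rangle$, lift the fixed loop representing $s(\xi\gamma,\beta^R)$ to a path in $\tilde W_i$ from $s(\xi,\gamma)\tilde o_\beta$ to $s(\xi,\gamma\beta^R)\tilde o_\beta$. Call this path a {\bf block}. The blocks of one coset form a bi-infinite path, and the corresponding sequence of loops is stationary. Because $p(s(\xi,\gamma))=\gamma$, this path lies in the boundary component of $\tilde W_i$ over the line corresponding to $\gamma\langle\beta\rangle$. In particular, paths of different cosets never meet the same wall.

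\emph{Step 2: most detours are not repeated.} Call a detour of a block {\bf good} if no other detour of any block lies in the same wall. Write
\[
\lambda=\langle\ell_\beta\rangle_\beta,\qquad \ell_n=\EE\,\ell_\beta(w_{\beta,n}),\qquad m_n=\EE\,m_\beta(w_{\beta,n}).
\]
We claim that the expected number of good detours in a block is at least $2R\lambda-\ell_R$.

Consider $K$ consecutive blocks. They contain $K\ell_R$ detours on average. Every wall that separates their two ends contains one of these detours. So the expected number of walls used is at least $\ell_{KR}\geq KR\lambda$. The number of walls used exactly once is at least twice the number of walls used, minus the number of detours. Its expected value is therefore at least $K(2R\lambda-\ell_R)$.

Let $n_J$ be the expected number of detours in a block whose wall contains no other detour of that block or of the $J$ blocks on either side. For $K>2J$, stationarity gives
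\[
K(2R\lambda-\ell_R)\leq(K-2J)\,n_J+2J\ell_R.
\]
Letting $K\to\infty$ gives $n_J\geq2R\lambda-\ell_R$. By Step 1, $n_J$ decreases to the expected number of good detours as $J\to\infty$. This proves the claim.

\emph{Step 3: a quasimorphism on the base.} Let $\Omega=\Omega(\xi,\zeta)$ be the set of oriented paths of length $L$ in $\calT$ contained in the trace of a good detour, with the orientation of that detour. Replacing $(\xi,\zeta)$ by $(\xi\gamma,\gamma^{-1}\zeta)$ translates all blocks, and hence $\Omega$, by $s(\xi,\gamma)^{-1}$. Fix a vertex $x$ of $\calT$. By Lemma~\ref{lem:tree},
\[
\phi(\gamma):=\EE\,f_\Omega\big(x,s(\xi,\gamma)x\big)
\]
is a quasimorphism on $\Gamma_i$ of defect at most $3L$. Thus \eqref{eq:four} gives
\begin{equation}\label{eq:upper}
\sum_\beta\bar\phi(\beta)\leq12L.
\end{equation}

\emph{Step 4: its value on the boundary.} Up to an error bounded independently of $K$, the number $\phi(\beta^{KR})$ is the expected value of $f_\Omega$ between the ends of $K$ consecutive blocks. Here we use that $s(\cdot,\beta^j)$ takes finitely many values for $0\leq j<R$.

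A block representing $\delta_\beta^Nw$ consists of $\ell_\beta(w)$ detours and $\ell_\beta(w)+1$ connecting paths. The latter traverse at most $C\,m_\beta(w)$ edges of $\calT$ in total. By Lemma~\ref{lem:overlap}, the value of $f_\Omega$ between the ends of a detour is at least $N-L$ if the detour is good, and is zero otherwise. Add up these contributions with Lemma~\ref{lem:tree}, use Step 2, and let $K\to\infty$. The result is
\[
R\,\bar\phi(\beta)\geq(N-L)(2R\lambda-\ell_R)-C\,m_R-3L(2\ell_R+1).
\]
Insert this in \eqref{eq:upper} and let $R\to\infty$. Since $\ell_R/R\to\lambda$ and $m_R/R\to\langle m_\beta\rangle_\beta$, we get
\[
\sum_\beta\Big((N-7L)\langle\ell_\beta\rangle_\beta-C\langle m_\beta\rangle_\beta\Big)\leq12L.
\]

Finally, add the inequalities for $i=1$ and $i=2$. By Lemma~\ref{lem:partner}, the sum of $\langle m_\beta\rangle_\beta$ over the eight circles is $2\Lambda$.
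\end{proof}

\begin{thm}\label{thm:main}
For all sufficiently large $N$, the bundle $E_N$, with fiber of genus $4$ and base of genus $3$, has no measured section.
\end{thm}

\begin{proof}
Suppose that it has one. We estimate in two ways the sum over the eight circles
\[
S:=\sum_\beta\lim_{n\to\infty}\frac1n\,\EE\,\varphi\big(s(\cdot,\beta^n)\big)=\sum_\beta\langle\varphi\circ\delta_\beta^N\rangle_\beta.
\]

By Lemma~\ref{lem:fr}, $\varphi_1$ is at bounded distance from a quasimorphism of defect at most $1/2$. Average that quasimorphism as in \eqref{eq:average} and apply \eqref{eq:four}. This shows that the four circles of $W_1$ contribute at most $2$ to $S$. The four circles of $W_2$ contribute $0$, because $\varphi_2$ has defect $0$. Hence
\[
S\leq2.
\]

On the other hand, Lemma~\ref{lem:normal}(3) gives $S\geq\sum_\beta\langle\varphi\rangle_\beta-\Lambda$. For each of the four pairs of circles, Lemma~\ref{lem:partner}, the definition \eqref{eq:eta} and Lemma~\ref{lem:normal}(2) give
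\[
\langle\varphi\rangle_\beta+\langle\varphi\rangle_{\beta'}=a_\beta+\langle\eta_\beta\rangle_\beta\geq a_\beta-C\big(\langle\ell_\beta\rangle_\beta+\langle\ell_{\beta'}\rangle_{\beta'}\big).
\]
The four values of $a_\beta$ are $2,\frac13,0,0$. Therefore
\[
S\geq\tfrac73-(C+1)\Lambda.
\]

The two estimates force $\Lambda\geq1/(3C+3)$. This contradicts Proposition~\ref{prop:crossings} as soon as $N>7L+2C+72L(C+1)$. The constants $C$ and $L$ depend neither on $N$ nor on the measured section, so the theorem follows.
\end{proof}

\section{Consequences of the main theorem}\label{sec:consequences}

Combining Theorem~\ref{thm:main} with Lemma~\ref{lem:sources} gives the two results announced in the introduction.

\begin{cor}\label{cor:main}
For all sufficiently large $N$:
\begin{enumerate}
\item The bundle $E_N\to\Sigma$ has no multisection. Equivalently, its sequence \eqref{eq:extension} does not split over any subgroup of finite index.
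\item No pullback of $E_N$ to a finite covering of $\Sigma$ has a flat structure, smooth or topological, whose holonomy preserves a Borel probability measure on the fiber. In particular, $E_N$ has no flat connection with area preserving holonomy.
\end{enumerate}
\end{cor}

The first statement answers Mess's question. The second shows that the fiber sum in the theorem of Kotschick and Morita \cite{KM} cannot be omitted, nor replaced by a finite covering of the base. Both statements hold in arbitrarily large fiber genus.

\begin{cor}\label{cor:genus}
For every $k\geq1$ there is a bundle with fiber of genus $3k+1$ over a closed oriented surface that has both properties of Corollary~\ref{cor:main}.
\end{cor}

\begin{proof}
Take $N$ as in Theorem~\ref{thm:main}. Choose a subgroup $K\subset\pi_1(F)$ of index $k$, and a characteristic subgroup $K_0\subset\pi_1(F)$ of finite index contained in $K$. Put $\Delta=\pi_1(F)/K_0$. The centralizer of $\Delta$ in $G/K_0$ has finite index. It is a central extension of a closed surface group by the center of $\Delta$, so it splits over a covering of degree $|\Delta|$. Hence $G/K_0$ contains a subgroup $\Delta\times\Gamma'$, with $\Gamma'$ of finite index in $\Gamma$.

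Let $G'\subset G$ be the preimage of $(K/K_0)\times\Gamma'$. The corresponding finite covering of $E_N$ is a bundle over a closed surface, and its fiber has fundamental group $K$, hence genus $3k+1$. By Lemma~\ref{lem:sources}(1) it has no measured section.
\end{proof}

\begin{remark}
For $g=3k+1$, Corollary~\ref{cor:genus} implies the theorem of Chen and Salter \cite{CS} that the Birman exact sequence does not virtually split. It shows moreover that this failure is detected by a single homomorphism from a closed surface group to the mapping class group.
\end{remark}

Our construction leaves the following questions open.

\medskip
\textbf{Question 1.} Every bundle with fiber of genus $2$ has a multisection. Is there a bundle over a surface without one for every fiber genus $g\geq3$?

\medskip
\textbf{Question 2.} Our gluing is not holomorphic. Does every Kodaira fibration have a continuous multisection?

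\medskip
\textbf{Question 3.} Is $E_N$ flat for large $N$? By Corollary~\ref{cor:main}, the holonomy of a flat structure would have no invariant probability measure.

\begin{thebibliography}{LLSS}

\bibitem[Ati]{Ati} M. F. Atiyah, \emph{The signature of fibre-bundles}, in Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 73--84.

\bibitem[BH]{BH} R. \.I. Baykur and N. Hamada, \emph{Sections, pseudosections, and multisections of Lefschetz fibrations}, arXiv:2610.01776.

\bibitem[BCS]{BCS} M. Bestvina, T. Church and J. Souto, \emph{Some groups of mapping classes not realized by diffeomorphisms}, Comment. Math. Helv. 88 (2013), 205--220.

\bibitem[Bro]{Bro} R. Brooks, \emph{Some remarks on bounded cohomology}, in Riemann Surfaces and Related Topics, Ann. of Math. Stud. 97, 1981, 53--63.

\bibitem[Cal]{Cal} D. Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

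\bibitem[CS]{CS} L. Chen and N. Salter, \emph{The Birman exact sequence does not virtually split}, Math. Res. Lett. 28 (2021), 383--413.

\bibitem[CFL]{CFL} M. Clay, M. Forester and J. Louwsma, \emph{Stable commutator length in Baumslag--Solitar groups and quasimorphisms for tree actions}, Trans. Amer. Math. Soc. 368 (2016), 4751--4785.

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[GG]{GG} J.-M. Gambaudo and \'E. Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004), 1591--1617.

\bibitem[Gom]{Gom} R. E. Gompf, \emph{On sections of maps from 4-manifolds to the 2-sphere}, arXiv:2506.18066.

\bibitem[Hil]{Hil} J. A. Hillman, \emph{Sections of surface bundles}, Geom. Topol. Monogr. 19 (2015).

\bibitem[HP]{HP} J. A. Hillman and R. Pedrotti, \emph{On sections of Lefschetz fibrations and bundles over 2-complexes}, arXiv:2604.10943.

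\bibitem[IK]{IK} T. Ito and K. Kawamuro, \emph{Essential open book foliations and fractional Dehn twist coefficient}, Geom. Dedicata 187 (2017), 17--67.

\bibitem[JG]{JG} B. Jiang and J. Guo, \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. 160 (1993), 67--89.

\bibitem[Kir]{Kir} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2.2, 1997, 35--473.

\bibitem[Kod]{Kod} K. Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. 19 (1967), 207--215.

\bibitem[KM]{KM} D. Kotschick and S. Morita, \emph{Signatures of foliated surface bundles and the symplectomorphism groups of surfaces}, Topology 44 (2005), 131--149.

\bibitem[LR]{LR} C. J. Leininger and A. W. Reid, \emph{A combination theorem for Veech subgroups of the mapping class group}, Geom. Funct. Anal. 16 (2006), 403--436.

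\bibitem[LLSS]{LLSS} W. Li, D. Litt, N. Salter and P. Srinivasan, \emph{Surface bundles and the section conjecture}, Math. Ann. 386 (2023), 877--942.

\bibitem[Mal]{Mal} A. V. Malyutin, \emph{Twist number of (closed) braids}, St. Petersburg Math. J. 16 (2005), 791--813.

\bibitem[MT]{MT} K. Mann and B. Tshishiku, \emph{Realization problems for diffeomorphism groups}, in Breadth in Contemporary Topology, Proc. Sympos. Pure Math. 102, 2019, 131--156.

\bibitem[MM]{MM} H. A. Masur and Y. N. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem[Mor]{Mor} S. Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987), 551--577.

\bibitem[PC]{PC} P. Portilla Cuadrado, \emph{Positive factorizations of pseudoperiodic homeomorphisms}, arXiv:2001.08309.

\bibitem[Suc]{Suc} A. I. Suciu, \emph{Translated tori in the characteristic varieties of complex hyperplane arrangements}, Topology Appl. 118 (2002), 209--223.

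\end{thebibliography}

\end{document}
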